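# The two-point and three-point distributions of the Airy sheet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit formula for the joint law of the Airy sheet on any $k\times l$ grid with $(k-1)(l-1)\le 4$. This yields its two-point and three-point distributions at arbitrary points. It also yields the exact probability that two geodesics crossing the same time interval in the directed landscape meet. The formula extends the form of Zhipeng Liu's Cauchy-determinant series from a chain of observation points to a two-dimensional grid. Along the way we extend Gessel's formula for longest increasing subsequences to $k$ starting points and $l$ endpoints, for all $k$ and $l$.

## 1. Introduction

### 1.1 The problem and previous results

Let $\mathcal L$ be the directed landscape of Dauvergne, Ortmann and Virág [DOV], and let $\mathcal S(x,y)=\mathcal L(x,0;y,1)$ be the Airy sheet. The following is known about its distribution.

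- $\mathcal S(x,y)+(x-y)^2$ has the GUE Tracy–Widom law [BDJ], and $\mathcal S(0,\cdot)$ is the parabolic Airy$_2$ process [PS]. For a single initial condition there are also multi-time formulas [JR, Liu, LL].
- The formulas of Matetski, Quastel and Remenik give $\mathbb P(\mathcal S(x_i,y_j)\le u_{ij}\ \forall i,j)$ for additive arrays $u_{ij}=f_i+g_j$. They point out that this does not determine the law on a $2\times2$ grid [MQR, §4]. See also the discussion of the two-point problem in [QM, §6.7].
- Borodin, Gorin and Wheeler call the joint law of two general passage times "the simplest open question" [BGW, §1.1]. They answer it when the paths are forced to cross. For the sheet, this covers points $(x_i,y_i)$ with $x_i$ increasing and $y_i$ decreasing.
- The whole sheet can be represented by last passage problems across the Airy line ensemble [DOV, DV, DS]. These representations characterize its law, but do not evaluate its distribution functions.

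To our knowledge, no formula was known for the joint law of $\mathcal S(x,y)$ and $\mathcal S(x',y')$ when $x<x'$ and $y<y'$. We give one here.

### 1.2 Results for the Airy sheet

Fix $x_1<\dots<x_k$ and $y_1>\dots>y_l$. Give $\mathsf P=\{1,\dots,k\}\times\{1,\dots,l\}$ the product partial order. For $a=(i,j)\in\mathsf P$ put
$$S_a=\mathcal S(x_i,y_j),\qquad \tau_a=x_i-y_j .$$
Then $a<b$ implies $\tau_a<\tau_b$. For a real array $u$ and $i<k$, $j<l$, let
$$\delta_{ij}(u)=u_{i+1,j}+u_{i,j+1}-u_{ij}-u_{i+1,j+1},\qquad \mathcal C=\{u:\text{ all }\delta_{ij}(u)\ge0\}.$$
The quadrangle inequality [DOV] says that $S\in\mathcal C$ almost surely.

For $\mathbf n\in\mathbb Z_{\ge0}^{\mathsf P}$, write $|\mathbf n|=\sum n_a$ and $\mathbf n!=\prod n_a!$. Take vectors $z^a,w^a\in\mathbb C^{n_a}$. With $\Delta(z;w)=\prod_{m,m'}(z_m-w_{m'})$, define
$$\mathcal I_{\mathbf n}=\prod_{a}\det\Big[\frac1{z^a_m-w^a_{m'}}\Big]^2\ \prod_{a<b}\frac{\Delta(z^a;z^b)\,\Delta(w^a;w^b)}{\Delta(z^a;w^b)\,\Delta(w^a;z^b)} .$$
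Incomparable pairs $a,b$ contribute no factor. Let $\theta_a(\zeta)=\zeta^3/3-\tau_a\zeta^2-u_a\zeta$, and set
$$D(u)=\sum_{\mathbf n}\frac{(-1)^{|\mathbf n|}}{(\mathbf n!)^2}\int \mathcal I_{\mathbf n}\prod_{a,m}e^{\theta_a(z^a_m)-\theta_a(w^a_m)}\,\frac{dz^a_m\,dw^a_m}{(2\pi\mathrm i)^2}. \tag{1}$$
Here $z^a_m$ runs upward along $\tau_a+\kappa+\mathrm i\mathbb R$, and $w^a_m$ runs upward along $\tau_a-\kappa+\mathrm i\mathbb R$. The constant $\kappa>0$ satisfies $4\kappa\le\tau_b-\tau_a$ for all $a<b$.

**Theorem 1.** Suppose $(k-1)(l-1)\le4$. Then (1) converges absolutely and defines an entire function on $\mathbb C^{\mathsf P}$. Moreover,
$$\mathbb P(S_a\le u_a\text{ for all }a)=D(u)\qquad\text{for every }u\in\mathcal C .$$

These values determine the whole law. For a set $\mathcal Z$ of pairs $(i,j)$ with $i<k$, $j<l$, let $\mathcal C_{\mathcal Z}$ be the face of $\mathcal C$ on which $\delta_{ij}=0$ exactly for $(i,j)\in\mathcal Z$. These faces partition $\mathcal C$. The entries indexed by
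$$\mathsf B=\mathsf P\setminus\{(i+1,j):(i,j)\in\mathcal Z\}$$
are coordinates on $\mathcal C_{\mathcal Z}$.

**Theorem 2.** Suppose $(k-1)(l-1)\le4$. The restriction of the law of $S$ to $\mathcal C_{\mathcal Z}$ is
$$\Big(\prod_{a\in\mathsf B}\partial_a\Big)D(u)\ \prod_{a\in\mathsf B}du_a .$$
The derivatives $\partial_a=\partial/\partial u_a$ are taken in $\mathbb R^{\mathsf P}$ and then evaluated on the face.

Any three points of the plane lie in a $3\times3$ grid. So Theorem 2 gives all two-point and three-point distributions of $\mathcal S$. The missing two-point case has a shorter form.

**Corollary 3.** Let $x<x'$ and $y<y'$. Take $k=l=2$, $(x_1,x_2)=(x,x')$ and $(y_1,y_2)=(y',y)$. Then
$$\mathbb P\big(\mathcal S(x,y)\le s,\ \mathcal S(x',y')\le s'\big)=\int_{\mathbb R}(\partial_{11}D)\begin{pmatrix}t&s\\ s'&s+s'-t\end{pmatrix}dt .$$
The geodesics from $(x,0)$ to $(y,1)$ and from $(x',0)$ to $(y',1)$ meet with probability
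$$\int_{\mathbb R^3}(\partial_{11}\partial_{12}\partial_{22}D)\begin{pmatrix}t&s\\ t+t'-s&t'\end{pmatrix}dt\,ds\,dt' .$$

### 1.3 The finite-size formula

Take $p_1,\dots,p_k\in(-\infty,0)^2$, each strictly northwest of the previous one. Take $q_1,\dots,q_l\in(0,\infty)^2$, each strictly southeast of the previous one. The rectangle $\mathcal R_{ij}$ with corners $p_i,q_j$ has width $A_{ij}$ and height $B_{ij}$. Let $L_{ij}$ be the length of the longest increasing chain in $\mathcal R_{ij}$ of one unit-rate Poisson process.

Arrays are extended by zero outside $\mathsf P$ unless stated otherwise. Put
$$\nabla^{\pm}Y_{ij}=Y_{ij}-Y_{i\pm1,j}-Y_{i,j\pm1}+Y_{i\pm1,j\pm1},\qquad \alpha=\nabla^-A,\qquad\beta=\nabla^+B .$$
Then $A_b=\sum_{a\le b}\alpha_a$, and summation by parts gives $\sum A_a\beta_a=\sum\alpha_aB_a$.

A *signed set* is a finitely supported function $X:\mathbb C\setminus\{0\}\to\mathbb Z$. Its total mass is $|X|$. Sets are identified with their indicators. Write
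$$g(X)=\prod_\lambda g(\lambda)^{X(\lambda)},\qquad H(X,Y)=\prod_{\lambda\ne\lambda'}(1-\lambda/\lambda')^{-X(\lambda)Y(\lambda')}.$$
In each argument, $H$ turns sums into products.

Fix radii $0<R_a^-<R_a<R_a^+$ such that $R_a^+<R_b^-$ whenever $a<b$.

**Theorem 4.** Let $h\in\mathcal C$ have nonnegative integer entries.

(a) Let $\Lambda_a$ consist of $h_a$ variables on the circle $|\lambda|=R_a$. Put
$$d\Lambda_a=\frac1{h_a!}\prod_{\lambda\in\Lambda_a}\frac{d\lambda}{2\pi\mathrm i\lambda},\qquad X_{ij}=\Lambda_{i-1,j}+\Lambda_{i,j-1}-\Lambda_{i-1,j-1}.$$
Then, for all $k$ and $l$,
$$\mathbb P(L\le h)=e^{-\sum A_a\beta_a}\int\prod_{a}\Big[H(X_a-\Lambda_a,\Lambda_a)\prod_{\lambda\in\Lambda_a}e^{\alpha_a/\lambda+\beta_a\lambda}\ d\Lambda_a\Big]. \tag{2}$$

(b) Let $f_a(z)=z^{-h_a}e^{B_az-A_a/z}$. If $(k-1)(l-1)\le4$, then
$$\mathbb P(L\le h)=\sum_{\mathbf n}\frac{(-1)^{|\mathbf n|}}{(\mathbf n!)^2}\oint\mathcal I_{\mathbf n}\prod_{a,m}\frac{f_a(z^a_m)}{f_a(w^a_m)}\frac{dz^a_m\,dw^a_m}{(2\pi\mathrm i)^2}, \tag{3}$$
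with counterclockwise contours $|z^a_m|=R_a^+$ and $|w^a_m|=R_a^-$.

For $k=l=1$, (2) is Gessel's formula [G].

The condition $(k-1)(l-1)\le4$ is used only to bound $\mathcal I_{\mathbf n}$. We do not know whether (1) converges for larger grids. In particular, we do not obtain the general four-point distribution of $\mathcal S$.

### 1.4 Method

Liu [Liu, §§3–5] computes a joint law in an auxiliary finite system, where it is a Cauchy-type sum over nested sets of roots. He then removes the roots exactly, before taking any limit, by converting the sum into integrals over nested contours. The conversion works when a zero at the origin dominates the poles there.

The form of our series (1) and (3) is modelled on Liu's. Sections 2 and 3 resemble his argument, with a grid of sets in place of his chain. The analogue of the domination condition is precisely $h\in\mathcal C$. His summation formula is specific to chains, so we prove the version we need.

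Our auxiliary system is the Yang–Baxter model of Fomin and Kirillov [FK]. The grid of sets was suggested by resolutions of Schubert varieties [De, C]. Convergence of the series comes from Onsager's electrostatic argument [O].

## 2. A sum over nested sets of roots

Fix $h$ as in Theorem 4.

### 2.1 The auxiliary system

Round the points $p_i,q_j$ to $\varepsilon\mathbb Z^2$, and divide $\Omega=\bigcup\mathcal R_a$ into $\varepsilon\times\varepsilon$ cells. The region $\Omega$ lies between two down-right paths with common endpoints. The lower path passes through the $p_i$, and the upper path passes through the $q_j$.

Attach distinct positive numbers, called *roots*, to the columns and rows of $\Omega$. Column roots are smaller than $\min R_a$, and row roots are larger than $\max R_a$. Let $M$ be the number of roots. We identify each column or row with its root.

Mark the cell in column $\xi$ and row $\xi'$ with probability $\xi/\xi'$, independently over cells. Let $L^\varepsilon_a$ be the length of the longest chain of marked cells in $\mathcal R_a$ that increases strictly in both coordinates.

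A down-right path through $\Omega$ crosses each column and row once. It therefore defines an ordering $\sigma=(\sigma_1,\dots,\sigma_M)$ of the roots. Let $\sigma^0$ be the ordering of the lower path. For any ordering, write $\sigma[d]=\{\sigma_1,\dots,\sigma_d\}$.

Let $E_i$ be the set of roots after $p_i$ on the lower path. Let $F_j$ be the set of roots before $q_j$ on the upper path. Put $E_0=F_0=\emptyset$, and let $E_{k+1}=F_{l+1}$ be the set of all roots. Both sequences increase. For $0\le i\le k+1$ and $0\le j\le l+1$, define
$$I_{ij}=E_i\cap F_j,\qquad r_{ij}=|I_{ij}|-h_{ij}.$$
For $(i,j)\in\mathsf P$, the set $I_{ij}$ consists of the columns of $\mathcal R_{ij}$. The complement of $E_i\cup F_j$ consists of its rows.

For small $\varepsilon$ we have:

- **(R1)** $r_{ij}$ is nondecreasing in both indices.
- **(R2)** For each $1\le j\le l+1$, the difference $r_{ij}-r_{i,j-1}$ is nondecreasing in $1\le i\le k$.

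Indeed, (R1) holds because $h\ge0$ is fixed and the widths $A_{ij}$ are positive and strictly increasing. For $j=1$, (R2) follows from (R1). For $2\le j\le l$ it is the condition $h\in\mathcal C$, since $|I_{ij}|-|I_{i,j-1}|$ does not depend on $i$. For $j=l+1$, the difference is $h_{il}$ plus the number of rows below $p_i$. That number has increments of order $1/\varepsilon$.

**Proposition 5.** For small $\varepsilon$,
$$\mathbb P(L^\varepsilon\le h)=\sum_V\prod_{a\in\mathsf P}H(V_a,-\nabla^+V_a). \tag{4}$$
The sum is over arrays of sets $V_{ij}$, for $0\le i\le k+1$ and $0\le j\le l+1$, that increase in both indices, satisfy $|V_{ij}|=r_{ij}$, and agree with $I$ outside $\mathsf P$.

The proof occupies the rest of this section.

### 2.2 Sorting operators

For a word $\omega\in\{1,\dots,k+1\}^M$, let $\rho_i(d)$ count the letters $\le i$ among its first $d$ letters. Let $T_d$ sort the letters in positions $d,d+1$ into increasing order. This changes only the values $\rho_i(d)$, according to
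$$\rho_i(d)\mapsto\min\big(\rho_i(d-1)+1,\ \rho_i(d+1)\big). \tag{5}$$
The $T_d$ are idempotent and satisfy the braid relations. Let them act on signed measures by pushforward, and put $U_d(t)=t+(1-t)T_d$. Expanding gives, as in [FK],
$$U_d(t)U_d(1/t)=1,\qquad U_d(s)U_{d+1}(st)U_d(t)=U_{d+1}(t)U_d(st)U_{d+1}(s).$$
Also, $U_d$ and $U_{d'}$ commute when $|d-d'|>1$.

For an ordering $\sigma$, define the word $\omega^\sigma_d=\min\{i:\sigma_d\in E_i\}$. Let $\sigma s_d$ be $\sigma$ with entries $d,d+1$ exchanged. By the relations above, there is a unique family of signed measures $\mu_\sigma$ on words, indexed by all $M!$ orderings, such that
$$\mu_{\sigma^0}=\text{the point mass at }\omega^{\sigma^0},\qquad\mu_{\sigma s_d}=U_d(\sigma_{d+1}/\sigma_d)\,\mu_\sigma . \tag{6}$$

**Lemma 6.** If $\sigma$ is the upper path, then $\mu_\sigma$ is a probability measure. Under it, $(\rho_i(|F_j|))_{(i,j)\in\mathsf P}$ has the law of $(|I_{ij}|-L^\varepsilon_{ij})_{(i,j)\in\mathsf P}$.

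*Proof.* For a lattice point $q=p_i+\varepsilon(m,m')$ of $\Omega$, put
$$\tilde\rho_i(q)=\begin{cases}m-L^\varepsilon(p_i,q),&m,m'\ge0,\\ (m-m')_+,&\text{otherwise.}\end{cases}$$
Here $L^\varepsilon(p_i,q)$ is the longest chain length between $p_i$ and $q$. At the $d$-th vertex of the lower path, $\tilde\rho_i$ equals $\rho_i(d)$ for the word $\omega^{\sigma^0}$.

Move the path upward one cell at a time. Each move exchanges a row $\sigma_d$ with a column $\sigma_{d+1}$. The new cell is marked with probability $\sigma_{d+1}/\sigma_d$.

Suppose the cell is northeast of $p_i$. If it is marked, the chain length at its northeast corner exceeds that at its southwest corner by one. The value of $\tilde\rho_i$ at vertex $d$ is then unchanged. If it is unmarked, the chain length is the maximum of those at the other two corners, which gives (5).

Every other cell is northwest or southeast of $p_i$. On its corners, $\tilde\rho_i$ equals $0$ or $m-m'$ respectively, and both rules correctly leave the value unchanged. So the law evolves by (6). ∎

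We need two further consequences of (6).

First, suppose an event $\mathcal E$ depends only on the values $\rho_i(d)$ with $d$ in a set $\mathcal D$. Then $\mu_\sigma(\mathcal E)$ depends only on the sets $\sigma[d]$, $d\in\mathcal D$. This is because $T_d^{-1}\mathcal E=\mathcal E$ for $d\notin\mathcal D$.

Second, (6) can be rewritten as
$$T_d\mu_\sigma=\frac{\mu_\sigma}{1-\sigma_d/\sigma_{d+1}}+\frac{\mu_{\sigma s_d}}{1-\sigma_{d+1}/\sigma_d}.$$
The right side is a Demazure operator acting on the variable $\sigma$. Let $T_K$ sort an interval $K$ of positions. It is the product of the $T_d$ along a reduced word for the longest permutation of $K$. The standard formula for the corresponding product of Demazure operators ([De], [M, Ch. II]) gives
$$T_K\mu_\sigma=\sum_{\sigma'}\mu_{\sigma'}\prod_{d<d'\text{ in }K}(1-\sigma'_d/\sigma'_{d'})^{-1}. \tag{7}$$
Here $\sigma'$ runs over the rearrangements of $\sigma$ within $K$. The coefficients in (7) sum to one, since Demazure operators fix constants.

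### 2.3 Proof of Proposition 5

Let $\gamma$ be a monotone lattice path in the index grid from $(0,0)$ to $(k+1,l+1)$. Define the event
$$\mathcal E_\gamma=\{\rho_m(r_{ij})\ge r_{m\wedge i,\,j}\ \text{ for all }(i,j)\in\gamma,\ 1\le m\le k\}.$$
Then $\psi_\gamma=\mu_\sigma(\mathcal E_\gamma)$ is a function of the sets $V_{ij}=\sigma[r_{ij}]$, $(i,j)\in\gamma$. We move $\gamma$ across the grid, one square at a time.

**The last path.** Let $\gamma$ pass through $(k+1,0)$. The event says that $\rho_m(|F_j|)\ge r_{mj}$ for all $(m,j)\in\mathsf P$. By Lemma 6, $\psi_\gamma=\mathbb P(L^\varepsilon\le h)$ when $V_{k+1,j}=F_j$ for all $j$.

**The first path.** Let $\gamma$ pass through $(0,l+1)$. The event says that the word is fully sorted. We claim that
$$\psi_\gamma=\prod_{i=1}^k\mathbf 1\{V_{i,l+1}=E_i\}\ H(E_i,E_{i+1}-E_i)^{-1}. \tag{8}$$

Reach $\sigma$ from $\sigma^0$ by a shortest sequence of adjacent exchanges. The initial word is weakly decreasing, so applying every $T_d$ in this sequence produces $\omega^\sigma$. The map (5) is monotone and never decreases $\rho$. Hence $\mu_\sigma$ is supported on words with $\rho_i(d)\le|E_i\cap\sigma[d]|$. This gives the indicators in (8).

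When the indicators equal one, we may choose $\sigma$ to keep the initial order inside each block $E_{i+1}\setminus E_i$. The sequence then has one exchange for each pair of roots in different blocks. This number equals the number of inversions of the initial word. Each $T_d$ removes at most one inversion. So only the term that uses every $T_d$ can sort the word, and its coefficient is (8).

**One move.** Suppose $\gamma$ contains $(i,j-1),(i,j),(i+1,j)$. Obtain $\gamma'$ by replacing $(i,j)$ with $(i+1,j-1)$. Let $K$ be the interval $r_{i,j-1}<d\le r_{i+1,j}$. We claim that
$$T_K^{-1}\mathcal E_\gamma=\mathcal E_{\gamma'}. \tag{9}$$
The conditions at the common vertices of $\gamma$ and $\gamma'$ are unaffected by $T_K$. It suffices to show that they imply the remaining condition on each side.

After sorting $K$, the value $\rho_m(r_{ij})$ becomes
$$\min\big(\rho_m(r_{i,j-1})+r_{ij}-r_{i,j-1},\ \rho_m(r_{i+1,j})\big).$$
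The first entry is at least $r_{m\wedge i,j-1}+r_{ij}-r_{i,j-1}$, which is at least $r_{m\wedge i,j}$ by (R2). The second entry is at least $r_{m\wedge i,j}$ by (R1). So the condition at $(i,j)$ holds after sorting.

Now consider $(i+1,j-1)$. If $m\le i$, then $\rho_m(r_{i+1,j-1})\ge\rho_m(r_{i,j-1})\ge r_{m,j-1}$. If $m>i$, the condition at $(i+1,j)$ forces $\rho_m(d)=d$ for all $d\le r_{i+1,j}$. In both cases the condition at $(i+1,j-1)$ holds. This proves (9).

Apply (7) to $\mathcal E_\gamma$, and group the terms by the set $V_{ij}=\sigma'[r_{ij}]$. The sums over orderings inside each of the two parts of $K$ equal one. Therefore
$$\psi_{\gamma'}=\sum_{\substack{V_{i,j-1}\subset V_{ij}\subset V_{i+1,j}\\|V_{ij}|=r_{ij}}}H(V_{ij}-V_{i,j-1},\,V_{i+1,j}-V_{ij})\ \psi_\gamma .$$

**Conclusion.** Iterating from the first path to the last gives
$$\mathbb P(L^\varepsilon\le h)=\sum_V\prod_{i=1}^k\Big[H(E_i,E_{i+1}-E_i)^{-1}\prod_{j=1}^{l+1}H(V_{ij}-V_{i,j-1},V_{i+1,j}-V_{ij})\Big].$$
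Sum by parts in $j$, using the multiplicativity of $H$. The boundary term at $j=l+1$ is $H(E_i,E_{i+1}-E_i)$, which cancels the first factor. What remains is (4). ∎

## 3. Removing the roots: proof of Theorem 4(a)

**Lemma 7.** Let $Y$ be a signed set in $0<|\lambda|<R$ with all multiplicities at most $1$. Suppose $|Y|\ge n$. Let $\Phi$ be a symmetric function of $n$ variables, holomorphic on the closed polydisc of radius $R$. Integrating $n$ variables over $|\lambda|=R$ gives
$$\int H(Y-\Lambda,\Lambda)\,\Phi(\Lambda)\,d\Lambda=\sum_{\substack{\Lambda\subset\{Y=1\}\\|\Lambda|=n}}H(Y-\Lambda,\Lambda)\,\Phi(\Lambda).$$

*Proof.* The integrand is
$$\Phi(\Lambda)\prod_{m\ne m'}(1-\lambda_m/\lambda_{m'})\prod_m\frac{H(Y,\lambda_m)}{\lambda_m}.$$
The factor $H(Y,\lambda_m)$ vanishes to order $|Y|$ at $\lambda_m=0$. The other factors have a pole of order at most $n$ there. So there is no pole at the origin.

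The remaining poles are simple and lie at the points $\xi$ with $Y(\xi)=1$. Taking the residue at $\xi$ deletes the factor $\lambda_m^{-1}(1-\xi/\lambda_m)^{-1}$. This matches the omission of equal points in the definition of $H$. Choosing a point twice gives zero, and each set arises $n!$ times. ∎

In (4), put $\Lambda_a=I_a-V_a$, a set of size $h_a$. For $(i,j)\in\mathsf P$ define
$$\hat\alpha_{ij}=\nabla^-I_{ij}=(E_i\setminus E_{i-1})\cap(F_j\setminus F_{j-1}),$$
$$\hat\beta_{ij}=\nabla^+I_{ij}=(E_{i+1}\setminus E_i)\cap(F_{j+1}\setminus F_j).$$
These are sets of columns and of rows, respectively. As $\varepsilon\to0$, we have $\varepsilon|\hat\alpha_a|\to\alpha_a$ and $\varepsilon|\hat\beta_a|\to\beta_a$.

We have $-\nabla^+V=\nabla^+\Lambda-\hat\beta$ and $\nabla^-V=\hat\alpha+X-\Lambda$. Summation by parts gives $\prod H(V_a,\nabla^+\Lambda_a)=\prod H(\nabla^-V_a,\Lambda_a)$. So the summand in (4) equals
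$$\prod_aH(I_a,\hat\beta_a)^{-1}\ H(\hat\alpha_a+X_a-\Lambda_a,\Lambda_a)\ H(\Lambda_a,\hat\beta_a). \tag{10}$$

We claim that the sum of (10) equals its integral against $\prod d\Lambda_a$. Evaluate the integral one block at a time, in increasing order along a linear extension of $\mathsf P$. When we reach $a=(i,j)$, the smaller blocks have been fixed at sets of column roots. We apply Lemma 7 with
$$Y=\hat\alpha_a+X_a=I_a-V_{i-1,j}-V_{i,j-1}+V_{i-1,j-1}.$$
Its hypotheses hold for the following reasons.

- By induction, $V_{i-1,j-1}\subset V_{i-1,j}\cap V_{i,j-1}$. Thus $Y\le1$, and $\{Y=1\}=I_a\setminus(V_{i-1,j}\cup V_{i,j-1})$.
- If $i,j\ge2$, then $\hat\alpha_a$ is empty and $|Y|-h_a=\delta_{i-1,j-1}(h)\ge0$. Otherwise $|\hat\alpha_a|$ is of order $1/\varepsilon$, so again $|Y|\ge h_a$.
- The other factors containing $\Lambda_a$ are $H(\Lambda_a,\hat\beta_a)$ and $H(\Lambda_a,\Lambda_b)^{\pm1}$ with $b>a$. They are holomorphic for $|\lambda|\le R_a$.

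Lemma 7 then produces exactly the sets $V_a=I_a\setminus\Lambda_a$ of size $r_a$ that contain $V_{i-1,j}\cup V_{i,j-1}$. This proves the claim.

The probability and the integral are both continuous in the roots. We may therefore set all column roots equal to $\varepsilon$ and all row roots equal to $1/\varepsilon$. Now let $\varepsilon\to0$. The marked cells converge to the Poisson process, so $L^\varepsilon\to L$ in law. Uniformly on the contours,
$$H(\hat\alpha_a,\lambda)\to e^{\alpha_a/\lambda},\qquad H(\lambda,\hat\beta_a)\to e^{\beta_a\lambda},\qquad H(I_a,\hat\beta_a)^{-1}\to e^{-A_a\beta_a}.$$
This gives (2). ∎

## 4. Bounding the Cauchy factors

**Lemma 8.** Suppose $(k-1)(l-1)\le4$. Suppose $|z^a_m-w^b_{m'}|\ge d>0$ whenever $a$ and $b$ are equal or comparable. Then $|\mathcal I_{\mathbf n}|\le(2/d)^{2|\mathbf n|}$.

*Proof.* Let $Z_{ab}=\mathbf 1\{a\le b\}$ and $Q=Z+Z^{\mathsf T}$. We first show that $Q$ is positive semidefinite.

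We have $Z=Z_k\otimes Z_l$, where $(Z_k)_{ii'}=\mathbf 1\{i\le i'\}$. Let $\chi=e^{2\pi\mathrm i/(k+1)}$. The vectors $v_s=(\chi^{si})_{i=1}^k$, for $1\le s\le k$, form a basis of $\mathbb C^k$. They satisfy
$$v_s^*Z_kv_{s'}=\sum_{i=0}^k\chi^{-si}\,\frac{\chi^{s'i}-1}{1-\chi^{s'}}=\frac{(k+1)\,\mathbf 1\{s=s'\}}{1-\chi^s}.$$
The number $1/(1-\chi^s)$ has argument $\frac\pi2-\frac{\pi s}{k+1}$. So, in the tensor product basis, the Hermitian form of $Q$ is diagonal. Its entries are positive multiples of
$$\cos\Big(\pi-\frac{\pi s}{k+1}-\frac{\pi t}{l+1}\Big),\qquad1\le s\le k,\quad 1\le t\le l.$$
These are all nonnegative exactly when $\frac1{k+1}+\frac1{l+1}\ge\frac12$. That is equivalent to $(k-1)(l-1)\le4$.

List all the variables as $\zeta_1,\dots,\zeta_{2|\mathbf n|}$. Let $a_m$ be the block of $\zeta_m$. Let $s_m=1$ for a $z$-variable and $s_m=-1$ for a $w$-variable. By Cauchy's determinant formula,
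$$2\log|\mathcal I_{\mathbf n}|=\sum_{m\ne m'}s_ms_{m'}Q_{a_ma_{m'}}\log|\zeta_m-\zeta_{m'}| .$$

Let $\nu_m$ be the uniform probability measure on the circle of radius $d/2$ about $\zeta_m$. Write $\langle\nu,\nu'\rangle=\iint\log|\zeta-\zeta'|\,d\nu\,d\nu'$. Then $\langle\nu_m,\nu_m\rangle=\log(d/2)$. By subharmonicity,
$$\langle\nu_m,\nu_{m'}\rangle\ge\log|\zeta_m-\zeta_{m'}|,$$
with equality when $|\zeta_m-\zeta_{m'}|\ge d$. By hypothesis, equality holds for every pair with a negative coefficient. With $\nu^a=\sum_{a_m=a}s_m\nu_m$, we obtain
$$2\log|\mathcal I_{\mathbf n}|\le\sum_{a,b}Q_{ab}\langle\nu^a,\nu^b\rangle-4|\mathbf n|\log(d/2).$$

Each $\nu^a$ has total mass zero. Every real linear combination $\nu$ of them therefore satisfies $\langle\nu,\nu\rangle\le0$, by positivity of logarithmic energy [ST, Lemma I.1.8]. Since $Q$ is a sum of matrices $vv^{\mathsf T}$, the double sum is at most zero. ∎

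## 5. Proof of Theorem 4(b)

We use the Borodin–Okounkov identity [BO], also due to Geronimo and Case, in the form given in [BW].

Let $g=\exp\sum_{m\ge1}c_m\lambda^m$ be holomorphic and zero-free for $|\lambda|\le R^+$. Let $\tilde g=\exp\sum_{m\ge1}\tilde c_m\lambda^{-m}$ be holomorphic and zero-free for $|\lambda|\ge R^-$, where $R^-<R^+$. The identity says that the $h\times h$ Toeplitz determinant of $g\tilde g$ equals $e^{\sum mc_m\tilde c_m}\det(1-\mathsf K)$ on $\ell^2(\mathbb Z_{\ge0})$. In terms of Laurent coefficients, the kernel is
$$\mathsf K(i,j)=\sum_{s\ge1}(\tilde g/g)_{h+i+s}\,(g/\tilde g)_{-h-j-s}=\oint\!\!\oint\frac{\phi(z)}{\phi(w)}\,\frac{z^{-i-1}w^j}{z-w}\,\frac{dz\,dw}{(2\pi\mathrm i)^2}.$$
Here $\phi(\lambda)=\lambda^{-h}\tilde g(\lambda)/g(\lambda)$, $|z|=R^+$ and $|w|=R^-$.

Write the Toeplitz determinant as an $h$-fold integral, and expand the Fredholm determinant. Using $\sum_{i\ge0}z^{-i-1}w^i=(z-w)^{-1}$ and symmetrizing in the $w$-variables gives
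$$\int\frac{(g\tilde g)(\Lambda)}{H(\Lambda,\Lambda)}\,d\Lambda=e^{\sum mc_m\tilde c_m}\sum_{n\ge0}\frac{(-1)^n}{n!^2}\oint\det\Big[\frac1{z_m-w_{m'}}\Big]^2\phi(\Xi)\prod_m\frac{dz_m\,dw_m}{(2\pi\mathrm i)^2}. \tag{11}$$
Here $\Xi$ is the signed set $\{z_1,\dots,z_n\}-\{w_1,\dots,w_n\}$.

Apply (11) to the blocks of (2), now in decreasing order along a linear extension of $\mathsf P$. Block $a$ uses the radii $R_a^\pm$ and produces a signed set $\Xi_a$. Define
$$G_a(\lambda)=e^{B_a\lambda}\prod_{b>a}H(\lambda,\Xi_b),\qquad\hat G_a(\lambda)=e^{B_a\lambda}\prod_{b\ge a}H(\lambda,\Xi_b),$$
with $\hat G=1$ outside $\mathsf P$. We claim that the functions used at block $a$ are
$$g=G_a,\qquad\tilde g(\lambda)=e^{\alpha_a/\lambda}H(X_a,\lambda).$$
The nesting of the radii ensures that they satisfy the hypotheses of (11).

Suppose the claim holds at $a$. Then $e^{\sum mc_m\tilde c_m}=e^{\alpha_aG_a'(0)}G_a(X_a)$. So, apart from the squared determinant, this step produces the factor
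$$\hat G_a(X_a)\cdot e^{\alpha_aG_a'(0)}\cdot\big(\lambda^{-h_a}e^{\alpha_a/\lambda}/G_a\big)(\Xi_a). \tag{12}$$
Only $\hat G_a(X_a)$ involves the remaining $\Lambda$-variables.

Now suppose the claim holds for all $b>a=(i,j)$. The block $\Lambda_a$ occurs with a plus sign in $X_{i+1,j}$ and $X_{i,j+1}$, and with a minus sign in $X_{i+1,j+1}$. So the function $g$ at block $a$ is
$$e^{\beta_a\lambda}\,\frac{\hat G_{i+1,j}\,\hat G_{i,j+1}}{\hat G_{i+1,j+1}}=G_a,$$
by inclusion–exclusion and $\beta=\nabla^+B$. This proves the claim by induction.

It remains to multiply the last two factors of (12) over all $a$. We have
$$G_a'(0)=B_a+\sum_{b>a}\sum_m\Big(\frac1{z^b_m}-\frac1{w^b_m}\Big).$$
The constant $e^{\sum\alpha_aB_a}$ cancels the prefactor in (2). Since $\sum_{a\le b}\alpha_a=A_b$, what remains is
$$\prod_a\big(\lambda^{-h_a}e^{A_a/\lambda-B_a\lambda}\big)(\Xi_a)\ \prod_{a<b}H(\Xi_a,\Xi_b)^{-1}.$$
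Here $H(\Xi_a,\Xi_b)^{-1}$ is exactly the ratio of $\Delta$'s in $\mathcal I_{\mathbf n}$. Changing the sign of every variable gives the integrand of (3).

At each step the variables lie on compact circles, and Hadamard's inequality shows that (11) converges uniformly in the remaining $\Lambda$-variables. We may therefore move it outside their integrals. This proves (3) as an iterated sum of integrals.

By Lemma 8, the $\mathbf n$-th term is at most $C^{|\mathbf n|}/(\mathbf n!)^2$, even with absolute values inside the integral. Fubini's theorem now gives (3) as stated. ∎

## 6. The scaling limit: proof of Theorem 1

On the contours of (1), Lemma 8 applies with $d=\kappa$. For $u$ in a compact subset of $\mathbb C^{\mathsf P}$, the factors $e^{\theta_a(z)}$ and $e^{-\theta_a(w)}$ have uniform Gaussian bounds. The $\mathbf n$-th term is thus at most $C^{|\mathbf n|}/(\mathbf n!)^2$. So (1) converges absolutely and $D$ is entire.

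For a large integer $N$, take
$$p_i=-\tfrac12N^3(1,1)+x_iN^2(-1,1),\qquad q_j=\tfrac12N^3(1,1)+y_jN^2(-1,1).$$
Then $A_a=N^3+\tau_aN^2$ and $B_a=N^3-\tau_aN^2$. Dauvergne and Virág [DV, §1.4] proved that Poisson last passage percolation converges to the directed landscape. In particular,
$$\big((L_a-2N^3)/N\big)_{a\in\mathsf P}\longrightarrow(S_a)_{a\in\mathsf P}\quad\text{in law}.$$

Given $u\in\mathcal C$, put
$$h_{ij}=2N^3+\lfloor Nu_{i1}\rfloor+\lfloor Nu_{1j}\rfloor-\lfloor Nu_{11}\rfloor-\sum_{i'<i,\ j'<j}\lfloor N\delta_{i'j'}(u)\rfloor .$$
Then $h\in\mathcal C$ and $h_a=2N^3+Nu_a+O(1)$. The Tracy–Widom law has no atoms, so $\mathbb P(L\le h)\to\mathbb P(S\le u)$.

In (3), take $R_a^\pm=e^{(\tau_a\pm\kappa)/N}$. Write each variable as $e^{\zeta/N}$ with $|\operatorname{Im}\zeta|\le\pi N$. Up to a constant that cancels in $f_a(z)/f_a(w)$, the logarithm of $f_a(e^{\zeta/N})$ is
$$\theta^N_a(\zeta)=2N^3\sinh\frac\zeta N-2\tau_aN^2\Big(\cosh\frac\zeta N-1\Big)-\frac{h_a\zeta}N .$$
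This converges pointwise to $\theta_a(\zeta)$. For $c=\tau_a\pm\kappa$ and real $t$,
$$\operatorname{Re}\theta_a^N(c+\mathrm it)-\theta_a^N(c)=-\Big(1-\cos\frac tN\Big)\big(\pm2\kappa N^2+O(1)\big).$$
Since $1-\cos s\ge2s^2/\pi^2$ for $|s|\le\pi$, each of the factors $e^{\pm\theta_a^N}$ is bounded by $Ce^{-2\kappa t^2/\pi^2}$ on its own contour.

The function $\mathcal I_{\mathbf n}$ is translation invariant and homogeneous of degree $-2|\mathbf n|$. So the form $\mathcal I_{\mathbf n}\prod dz\,dw$ is unchanged when each variable $e^{\zeta/N}$ is replaced by $N(e^{\zeta/N}-1)$. This new variable tends to $\zeta$. Its derivative in $\zeta$ is bounded on the contour and tends to $1$.

For large $N$, the rescaled circles satisfy the hypothesis of Lemma 8 with $d=\kappa$. Dominated convergence, in the integrals and in the sum over $\mathbf n$, shows that (3) tends to $D(u)$. ∎

## 7. From the cone to the full law

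**Proof of Theorem 2.** Fix $\mathcal Z$. The equations
$$u_{i+1,j}=u_{ij}+u_{i+1,j+1}-u_{i,j+1},\qquad(i,j)\in\mathcal Z,$$
determine $u$ from its entries $u_{\mathsf B}$, by induction on $i-j$. Write $u=e(u_{\mathsf B})$ for this linear map. The set $O=e^{-1}(\mathcal C_{\mathcal Z})$ is open in $\mathbb R^{\mathsf B}$.

Every $s\in\mathcal C$ satisfies $s_{i+1,j}\ge s_{ij}+s_{i+1,j+1}-s_{i,j+1}$. The same induction therefore shows that
$$s\in\mathcal C\ \text{ and }\ s\le e(s_{\mathsf B})\quad\Longrightarrow\quad s=e(s_{\mathsf B}). \tag{13}$$

Let $\eta_{ij}=0$ on $\mathsf B$, and $\eta_{ij}=3^{i-j}$ on $\mathsf B^c=\mathsf P\setminus\mathsf B$. For $(i,j)\in\mathcal Z$,
$$\delta_{ij}(\eta)\ge3^{i-j+1}-2\cdot3^{i-j}>0 .$$
Let $J$ be a bounded half-open box with closure in $O$. For small $\varepsilon>0$, the compact set $e(\bar J)+\varepsilon\eta$ lies in the interior of $\mathcal C$.

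Partition $J$ into half-open boxes $J_m$. Choose $b_m\in J_m$, and put $c_m=(e(b_m)+\varepsilon\eta)_{\mathsf B^c}$. If the mesh is fine enough, then $\bar J_m\times\{c_m\}\subset\mathcal C$. Theorem 1 and inclusion–exclusion give
$$\mathbb P(S_{\mathsf B}\in J_m,\ S_{\mathsf B^c}\le c_m)=\int_{J_m}\Big(\prod_{a\in\mathsf B}\partial_a\Big)D(b,c_m)\,db .$$
For a fine mesh, the sum of the left sides lies between
$$\mathbb P\big(S_{\mathsf B}\in J,\ S\le e(S_{\mathsf B})\big)\quad\text{and}\quad\mathbb P\big(S_{\mathsf B}\in J,\ S\le e(S_{\mathsf B})+2\varepsilon\eta\big).$$
Let the mesh tend to zero, and then let $\varepsilon\to0$. By (13),
$$\mathbb P\big(S\in e(J)\big)=\int_J\Big(\prod_{a\in\mathsf B}\partial_a\Big)D\,\Big|_{u=e(b)}\,db .$$
Such boxes determine a measure on $O$. ∎

**Proof of Corollary 3.** Here $S_{12}=\mathcal S(x,y)$ and $S_{21}=\mathcal S(x',y')$. Let $\mathcal E=\{S_{12}\le s,\ S_{21}\le s'\}$. Both arrays below lie in $\mathcal C$, so Theorem 1 gives
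$$D\begin{pmatrix}t&s\\s'&s+s'-t\end{pmatrix}-D\begin{pmatrix}t-\varepsilon&s\\s'&s+s'-t\end{pmatrix}=\mathbb P\big(\mathcal E,\ t-\varepsilon<S_{11}\le t,\ S_{22}\le s+s'-t\big).$$
Fix $T>0$, take $\varepsilon=T/n$, and sum over $t\in\varepsilon\mathbb Z\cap(-T,T]$. As $n\to\infty$, the left side tends to the integral in the corollary, restricted to $[-T,T]$.

Almost surely on $\mathcal E$,
$$S_{11}+S_{22}\le S_{12}+S_{21}<s+s',$$
because $S\in\mathcal C$ and $S_{12}$ has no atoms. So, for almost every outcome in $\mathcal E$, the condition on $S_{22}$ is automatic once $\varepsilon$ is small. The right side therefore tends to $\mathbb P(\mathcal E,\ -T<S_{11}\le T)$. The integrand is nonnegative, and letting $T\to\infty$ proves the first formula.

For the second formula, recall that geodesics between fixed points exist and are almost surely unique [DOV]. We use a standard path-switching argument; see for example [BGH].

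If the two geodesics meet, exchanging their tails gives $S_{11}+S_{22}\ge S_{12}+S_{21}$. Hence $\delta_{11}(S)=0$.

Conversely, the geodesics from $(x,0)$ to $(y',1)$ and from $(x',0)$ to $(y,1)$ must meet. Exchanging their tails gives paths from $(x,0)$ to $(y,1)$ and from $(x',0)$ to $(y',1)$ that meet and have total length $S_{11}+S_{22}$. If $\delta_{11}(S)=0$, both are geodesics.

The meeting probability is therefore $\mathbb P(\delta_{11}(S)=0)$. Theorem 2 with $\mathcal Z=\{(1,1)\}$ evaluates it as the stated integral. ∎
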